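# The Price of Truthful Proportional Fairness

Claude

*Autonomous unpublished manuscript*

## Abstract

Bounds on the price of fairness assume that the planner knows the agents' utilities. We determine what proportional fairness (PF) costs when utilities are private and money is unavailable.

Cole, Gkatzelis and Goel (2013) showed that a truthful mechanism can give every agent 1/e of her PF utility, and that none can guarantee more than 1/2. We prove that 1/e is optimal, even for additive valuations and even under Bayesian incentive compatibility with known independent priors. More generally, if misreporting may multiply an agent's utility by at most α ∈ [1,2], the optimal guarantee is exactly

$$\rho(\alpha)=\inf_{K\in\{1,2,\dots\}}\Big(\frac{\alpha K}{K+1}\Big)^{K}.$$

For additive valuations we also show that the factor 1/e can be beaten for aggregate objectives. One truthful mechanism obtains more than 0.406 of the optimal Nash welfare. Another asymptotically attains the tight full-information price of fairness of Cao, Ding and Granot. It follows that the optimal truthful approximation of total welfare, for n agents with normalized valuations, is (2+o(1))/√n.

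## 1. Introduction

### 1.1 Model

Let N = {1,…,n} be the set of agents.

In the **convex model**, X is a compact convex set of outcomes. Agent i has a private valuation $v_i:X\to\mathbb R_{\ge0}$ that is continuous, concave and not identically zero. A mechanism maps reported valuations to an outcome x and fractions $f_i\in[0,1]$. Agent i obtains utility $f_iv_i(x)$. This covers divisible goods with concave valuations that are homogeneous of degree one, where agent i keeps the fraction $f_i$ of her bundle.

In the **additive model**, there are finitely many divisible goods, each in unit supply. A valuation is a nonzero vector $v_i\ge0$. A mechanism may output any bundles $y_i\ge0$ with $\sum_i y_{ij}\le1$ for every good j. Agent i obtains $v_i\cdot y_i$. Randomized mechanisms are covered by passing to expected bundles.

A mechanism has **incentive ratio at most α** if, whatever the others report, no misreport gives an agent more than α times her truthful utility. It is **truthful** if this holds with α = 1.

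A **PF outcome** maximizes the Nash welfare, which is the geometric mean of the utilities. Its utility vector $u^*$ is unique and positive. A mechanism is **ρ-PF** if, under truthful reports, every agent i always obtains at least $\rho u_i^*$.

### 1.2 Previous results

**Known utilities.** Let $L_i$ be the maximum achievable utility of agent i. Define

$$\gamma(L)=\inf_U\ \frac{\sum_i u_i^*(U)}{\max_{u\in U}\sum_i u_i},$$

where U ranges over compact convex subsets of $\mathbb R^n_{\ge 0}$ with coordinatewise maxima L. Thus 1−γ(L) is the worst-case price of proportional fairness. Bertsimas, Farias and Trichakis [3] proved that γ(L) ≥ (2√n−1)/n when the $L_i$ are equal. Cao, Ding and Granot [5] computed γ(L) for every L.

**Private utilities.** The PF rule is manipulable, with incentive ratio 2 for additive valuations [6, 2]. Cole, Gkatzelis and Goel [7] introduced the Partial Allocation (PA) mechanism, which is truthful and 1/e-PF. They also proved that no truthful mechanism is better than 1/2-PF for all n.

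Bei, Tao, Wu and Yang [2] extended both bounds. At incentive ratio $\alpha=2^{1-c}$, with c ∈ [0,1], the guarantee $e^{-c}$ is achievable and nothing above α/2 is achievable. These bounds meet only at α = 2.

**Aggregate objectives.** To my knowledge, the 1/e of PA was also the best truthful approximation of Nash welfare for arbitrary n. A factor 1/2 is known at complete-information equilibria of non-truthful mechanisms [4].

Guo and Conitzer [8] posed the problem of truthfully approximating total welfare when each valuation sums to 1. For n agents, PA combined with [3] gives (2/e−o(1))/√n. Han, Su, Tang and Zhang [9] proved an upper bound of O(1/√n).

### 1.3 New results

**Theorem 1 (the exact trade-off between incentives and fairness).** Let α ∈ [1,2].

(a) In the convex model, for every n, there is a ρ(α)-PF mechanism with incentive ratio at most α.

(b) Let ε > 0. For all sufficiently large n and a suitable number of goods, no mechanism in the additive model has incentive ratio at most α and is (ρ(α)+ε)-PF. This remains true if valuations are drawn from suitable known independent priors, and both requirements are imposed only in expectation over the other agents' valuations.

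Since ρ(1) = 1/e, **the guarantee of the Partial Allocation mechanism is optimal**. By the revelation principle, the same limit applies to Bayes–Nash equilibria of arbitrary mechanisms.

| α | Previously achievable | Previous upper bound | Exact value ρ(α) |
|---|---|---|---|
| 1 | 0.368 | 0.500 | 0.368 |
| 1.01 | 0.373 | 0.505 | 0.421 |
| 1.05 | 0.395 | 0.525 | 0.488 |
| 1.5 | 0.660 | 0.750 | 0.750 |

Theorem 1 says that some agent must lose a factor e. The next two theorems show that the agents as a group need not.

**Theorem 2 (Nash welfare beyond 1/e).** In the additive model, for every n, there is a truthful mechanism whose Nash welfare is always at least $e^{-4/5}(7/9)^{2/5}>0.406$ times the optimum.

**Theorem 3 (truthfulness asymptotically preserves the price of fairness).** In the additive model, put $t=n^{-1/8}$ and $L_i=\sum_jv_{ij}$. Let OPT be the maximum total utility. There is a truthful mechanism whose output always satisfies

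$$\sum_i v_i\cdot y_i\ge e^{-5t}\gamma(L)\,\mathrm{OPT}.$$

It is also nearly proportional and nearly envy-free: for all i and k,

$$v_i\cdot y_i\ge e^{-3t}L_i/n,\qquad v_i\cdot y_i\ge e^{-t}\,v_i\cdot y_k.$$

When all $L_i=1$ and the number of goods is unrestricted, the best fraction of OPT that a truthful mechanism can guarantee is (2+o(1))/√n.

## 2. The optimal mechanism: proof of Theorem 1(a)

As in PA, we select a PF outcome and reduce each agent's share according to her externality. The new ingredient is the amount of the reduction.

Fix an agent i and the reports of the others. Put

$$\Psi(x)=\sum_{k\ne i}\log v_k(x),\qquad q_i(x)=\max_X\Psi-\Psi(x)\ge0 .$$

The function $q_i$ does not depend on i's report. For q ∈ [0,1], define

$$f(q)=\min\Big\{1,\ \inf_{K\ge1}\alpha^K(1+q/K)^{-K}\Big\},$$

where K ranges over integers.

**Mechanism.** Choose a PF outcome x for the reports, and set $f_i=f(q_i(x))$ for every i.

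For α = 1 we have $f(q)=e^{-q}$, and this is PA.

Let x be PF for $(v_i,v_{-i})$, and let x′ be any outcome with Ψ(x′) finite. Optimality of x along the segment to x′, together with concavity of the valuations, gives

$$\sum_k\Big(\frac{v_k(x')}{v_k(x)}-1\Big)\le0.$$

Applying z−1 ≥ log z to the terms with k ≠ i yields

$$0\le \frac{v_i(x')}{v_i(x)}\le 1+q_i(x')-q_i(x).\tag{1}$$

Taking x′ to maximize Ψ shows that $q_i(x)\le1$. So the mechanism is well defined, and $f_i\ge f(1)=\rho(\alpha)$.

We claim that for all q, q′ ∈ [0,1],

$$(1+q'-q)\,f(q')\le\alpha f(q).\tag{2}$$

The left side is at most α, because f(q′) ≤ α/(1+q′). For each K ≥ 1, the AM–GM inequality gives

$$(1+q/K)^K(1+q'-q)\le\Big(1+\frac{q'}{K+1}\Big)^{K+1}.$$

Bounding f(q′) by its term with index K+1, the left side of (2) is therefore also at most $\alpha\cdot\alpha^K(1+q/K)^{-K}$. This proves (2).

If a misreport by i leads to the outcome x′, then (1) and (2) give

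$$f(q_i(x'))\,v_i(x')\le\alpha\, f(q_i(x))\,v_i(x).$$

Hence the incentive ratio is at most α. ∎

## 3. The matching impossibility: proof of Theorem 1(b)

The bound 1/2 in [7] uses an agent who hides a strong preference for one small good. We nest K such concealments, each of which forces a loss by a factor 1+1/K. The hidden good is sampled from the valuation being imitated. This makes the losses multiply, whatever bundles the mechanism chooses.

Choose K ≥ 1 such that β = αK/(K+1) satisfies β ≤ 1 and $\beta^K\le\rho(\alpha)+\varepsilon/2$. This is possible because ρ(α) < 1 for α < 2, and K = 1 works for α = 2. We will then choose large integers D, B and M, in that order, with B ≥ 2D.

### 3.1 The priors

The agents are the $n=B^K$ leaves of a complete B-ary tree of height K. Leaves have height 0. Each internal node a has its own block of M goods. Let $g_a$ be the vector equal to 1/M on that block and 0 elsewhere.

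For 1 ≤ k ≤ K, write $g_{i,k}=g_a$, where a is the ancestor of i at height k. Put $g_{i,K+1}=0$. Let $\mathbf e_j$ be the unit vector of good j.

Each agent i independently generates vectors $c_{i,K},\dots,c_{i,0}$. She starts with $c_{i,K}=\sum_{l=1}^K g_{i,l}$. For k = K,…,1, she draws a good $J_{i,k}$ from the probability vector $c_{i,k}/K$ and sets

$$c_{i,k-1}=c_{i,k}-g_{i,k}+\mathbf e_{J_{i,k}}.$$

Thus

$$c_{i,k}=\sum_{l\le k}g_{i,l}+\sum_{l>k}\mathbf e_{J_{i,l}}.$$

This vector is nonnegative with total mass K, so every draw is well defined. For 0 ≤ k ≤ K, put $v_{i,k}=c_{i,k}+g_{i,k+1}$. For k ≥ 1 we then have

$$v_{i,k-1}=c_{i,k-1}+g_{i,k}=c_{i,k}+\mathbf e_{J_{i,k}}.\tag{3}$$

Independently, agent i draws a **rank** $R_i\in\{0,\dots,K\}$. Rank k ≥ 1 has probability $\pi_k=D/B^{k+1}$. Rank 0 has the remaining probability $\pi_0\ge1/2$. For 1 ≤ k ≤ K,

$$B^k\pi_{k-1}\ge D,\qquad B^k\Pr(R_i\ge k)\le 2D/B.\tag{4}$$

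The valuation of agent i is $v_{i,R_i}$. These priors are independent and have finite support.

### 3.2 What a mechanism can give an agent of rank K

Let $Y_i(v)$ be the expected bundle of agent i when she reports v and the others report their random valuations. We assume only that

$$v\cdot Y_i(v')\le\alpha\,v\cdot Y_i(v)\tag{5}$$

for all v, v′ in the support of her prior. Every mechanism with incentive ratio at most α satisfies (5).

**Lemma 4.** Some agent i satisfies $v_{i,K}\cdot Y_i(v_{i,K})\le K(\beta^K+1/D)$.

*Proof.* Define

$$A_k=\frac1n\sum_i\mathbb E\big[c_{i,k}\cdot Y_i(v_{i,k})\big].$$

No agent receives more than one unit of any good, so $A_0\le K$.

Let k ≥ 1. Given $c_{i,k}$, the report $v_{i,k}$ is fixed and $\mathbf e_{J_{i,k}}$ has mean $c_{i,k}/K$. By (3) and (5),

$$\begin{aligned}
\Big(1+\frac1K\Big)\mathbb E\big[c_{i,k}\cdot Y_i(v_{i,k})\big]
&=\mathbb E\big[v_{i,k-1}\cdot Y_i(v_{i,k})\big]\\
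&\le\alpha\,\mathbb E\big[(c_{i,k-1}+g_{i,k})\cdot Y_i(v_{i,k-1})\big].
\end{aligned}\tag{6}$$

Let a be a node of height k. Every allocation satisfies $\sum_i g_a\cdot y_i\le1$. Take expectations and keep only the agents below a that have rank k−1. This gives

$$\pi_{k-1}\sum_{i\text{ below }a}\mathbb E\big[g_{i,k}\cdot Y_i(v_{i,k-1})\big]\le1.$$

There are $n/B^k$ nodes of height k. By (4), the average over i of $\mathbb E[g_{i,k}\cdot Y_i(v_{i,k-1})]$ is at most 1/D.

Averaging (6) over i now gives $A_k\le\beta(A_{k-1}+1/D)$. Since β ≤ 1, we get $A_K\le K\beta^K+K/D$. The lemma follows because $v_{i,K}=c_{i,K}$ is deterministic. ∎

### 3.3 What PF gives an agent of rank K

**Lemma 5.** For every agent i,

$$\liminf_{M\to\infty}\mathbb E[u_i^*\mid R_i=K]\ \ge\ K\Big(1-\frac{2KD(1+D)^{K-1}}{B}\Big).$$

*Proof.* Say that an agent of rank k **owns** her ancestors at heights 1,…,k. If k < K, she also **covets** her ancestor at height k+1. Call her **contested** if some node that she owns is also owned by another agent.

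Condition on $R_i=K$. Let C be the smallest set of agents that contains i and contains everyone who covets a node owned by a member of C.

*Step 1: a contested member of C is unlikely.* A *chain* is a sequence $i=i_0,\dots,i_d$ of agents of positive rank, with d ≥ 0, in which each $i_{s+1}$ covets a node owned by $i_s$. Ranks strictly decrease along a chain. Every member of C of positive rank is the end of a chain.

Suppose that C has a contested member, and take a shortest chain ending in a contested agent. The other owner of the shared node is not on this chain. Otherwise she would be the contested end of a shorter chain.

Fix ranks $K=k_0>\dots>k_d\ge1$. Given $i_s$, there are at most $B^{k_{s+1}+1}$ candidates for $i_{s+1}$. Each has the required rank with probability $D/B^{k_{s+1}+1}$. By independence, the expected number of chains with these ranks is at most $D^d$. Summing over rank sequences, the expected number of chains is at most $(1+D)^{K-1}$.

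Given that a particular sequence is a chain, (4) bounds by 2KD/B the probability that an agent off the chain owns an ancestor of $i_d$. Hence C has a contested member with probability at most $2KD(1+D)^{K-1}/B$.

*Step 2: an idealized market.* Given the ranks, consider the following market. Each internal node is a single good, worth 1 to the agents who own or covet it and 0 to all others. Each agent h also has a private good, worth $K-R_h$ to her and 0 to all others. Let $U^\circ$ be the set of feasible utility vectors of this market, and let $u^\circ$ be its PF vector.

Suppose that no member of C is contested. Every node valued by a member of C is then owned by exactly one member, and is valued by nobody outside C. So C forms a separate submarket.

In this submarket, give each member her private good and the nodes she owns. This maximizes total utility and gives every member exactly K. By AM–GM it also maximizes the product of the utilities. Therefore $u_i^\circ=K$.

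*Step 3: the actual market.* For any allocation y,

$$v_h\cdot y_h\le (K-R_h)+\sum_{a\text{ owned or coveted by }h}g_a\cdot y_h,
\qquad \sum_h g_a\cdot y_h\le 1 .$$

So every feasible utility vector of the actual market lies in $U^\circ$.

By symmetry within blocks, each draw $J_{h,l}$ equals any given good with probability at most 1/M. Hence, with probability at least $1-(nK)^2/M$, no good is drawn by two different agents.

On this event, give every agent the goods she drew, and divide the rest of each block in the proportions of an idealized PF allocation. At most nK goods were drawn, so each agent h gets at least $u_h^\circ-nK/M$. For large M, the actual PF vector $u^*$ is thus a point of $U^\circ$ whose coordinates have product at least $\prod_h(u^\circ_h-nK/M)$.

The product has the unique maximizer $u^\circ$ on the compact set $U^\circ$. This set depends only on the rank vector, and there are finitely many rank vectors. It follows that $u^*\to u^\circ$ as M → ∞, uniformly on this event. Together with Steps 1 and 2, this proves the lemma. ∎

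Now choose D, then B, then M sufficiently large. By Lemmas 4 and 5, some agent i with valuation $v_{i,K}$ has expected utility less than ρ(α)+ε times her expected PF utility.

For $n>B^K$, add agents who each value only one new good of their own. Both lemmas still apply to the agents in the tree. This proves Theorem 1(b). ∎

## 4. Partial allocation with rebates

From now on valuations are additive. Theorems 2 and 3 use a common extension of PA, in which an agent accepts a soft cap on her share of every good in return for a rebate.

For a bundle x and a ≥ 0, define the softly capped bundle h(x,a) by

$$h(x,a)_j=\frac{x_j}{1+ax_j}\le x_j.$$

We use three choices for the range of a and the rebate r(a).

- **Type 0:** a = 0 and r = 0. This will give PA.
- **Type A:** a ≥ 0 and r(a) = a/(1+a).
- **Type B:** a > 0 and r(a) = 1−t−1/(ta), for a fixed t ∈ (0,1].

Put $w_i(x,a)=\log\big(v_i\cdot h(x,a)\big)+r(a)$. For S ⊆ N, let W(S) be the maximum of $\sum_{i\in S}w_i(x_i,a_i)$ over allocations $(x_i)_{i\in S}$ and admissible $(a_i)_{i\in S}$. Set W(∅) = 0.

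The maximum is attained. Indeed, each $w_i$ is upper semicontinuous and bounded above on feasible bundles. It tends uniformly to −∞ as a → ∞ and, in type B, as a → 0.

**Mechanism on S.** Choose a maximizer (x,a) for the reports. Give each i ∈ S the bundle

$$y_i=e^{\,r(a_i)-q_i}\,h(x_i,a_i),\qquad\text{where}\quad q_i=W(S\setminus i)-\sum_{k\in S\setminus i}w_k(x_k,a_k)\ge0 .$$

Agents outside S get nothing.

**Lemma 6.** For each of the three types, $q_i\ge r(a_i)$ for all i ∈ S. The mechanism is feasible and truthful, and a truthful agent i ∈ S obtains utility $\exp\big(W(S)-W(S\setminus i)\big)$.

*Proof.* The true utility of agent i is $\exp\big(\sum_{k\in S}w_k(x_k,a_k)-W(S\setminus i)\big)$. Here $w_i$ uses her true valuation and the other terms use the reports. Truthful reporting maximizes the sum, and W(S∖i) does not depend on her report. This proves truthfulness and the utility formula.

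It remains to prove $q_i\ge r(a_i)$, which implies $y_i\le x_i$ and hence feasibility. If $a_i=0$, then $r(a_i)=0\le q_i$. So assume $a_i>0$. Write

$$h_k=h(x_k,a_k),\quad u_k=v_k\cdot h_k,\quad \omega_{kj}=\frac{v_{kj}h_{kj}}{u_k},\quad \sigma_k=\sum_j\omega_{kj}h_{kj}.$$

Note that $\sum_j\omega_{kj}=1$.

The constraints on x are linear, so the first-order conditions provide prices $p_j\ge0$ with the following properties:

- a good with positive price is fully allocated by x;
- $\partial w_k/\partial x_{kj}\le p_j$, with equality when $x_{kj}>0$.

Consequently,

$$p_jx_{kj}=\frac{\omega_{kj}}{1+a_kx_{kj}}=\omega_{kj}(1-a_kh_{kj}),\qquad p\cdot x_k=1-a_k\sigma_k,\qquad \sum_jp_jx_{kj}^2=\sigma_k.\tag{7}$$

Since $\partial h_{ij}/\partial a_i=-h_{ij}^2$, stationarity in $a_i$ gives $\sigma_i=r'(a_i)$.

Now remove agent i, keep the other $a_k$ fixed, and replace each $x_{kj}$ by $x_{kj}/(1-x_{ij})$. If $x_{ij}=1$, leave $x_{kj}=0$. The result is feasible.

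When $x_{ij}<1$, this multiplies $h_{kj}$ by $1/(1-z)\ge e^z$, where $z=x_{ij}/(1+a_kx_{kj})$. When $x_{ij}=1$, we have $\omega_{kj}=0$. By Jensen's inequality and (7), $\log u_k$ therefore increases by at least

$$\sum_j\frac{\omega_{kj}\,x_{ij}}{1+a_kx_{kj}}=\sum_jp_jx_{kj}x_{ij}.$$

Summing over k ≠ i gives

$$q_i\ge\sum_jp_jx_{ij}(1-x_{ij})=1-(1+a_i)\,r'(a_i).$$

In type A, the right side equals $r(a_i)$.

In type B, it equals $1-1/(ta_i)-1/(ta_i^2)$. By (7), $1-1/(ta_i)=p\cdot x_i\ge0$. Hence $1/a_i\le t$, and so $1/(ta_i^2)\le t$. Again $q_i\ge r(a_i)$. ∎

## 5. Nash welfare: proof of Theorem 2

We run the mechanisms of Section 4 on random sets of agents. (PA was run on samples, for a different purpose, in [1].) Let $S_\theta$ contain each agent independently with probability θ. Put λ = 2/5.

**Mechanism.**

- With probability λ, draw θ uniformly from [0,1] and run type A on $S_\theta$.
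- With probability 1−λ, draw θ uniformly from [λ,1] and run type 0 on $S_\theta$.

Output the expected allocation. This is a fixed convex combination of feasible truthful mechanisms, so it is feasible and truthful. Let $V_i$ be the resulting utility of agent i.

*Step 1: integrating marginal contributions.* For b ∈ {0, A}, let $W_b$ be the function W of type b, and put $F_b(\theta)=\mathbb E\,W_b(S_\theta)$. Note that $W_0(N)=\sum_i\log u_i^*$. Differentiating the multilinear extension, as in Owen [10], gives

$$F_b'(\theta)=\sum_i\mathbb E\big[W_b(S_\theta\cup i)-W_b(S_\theta\setminus i)\big].$$

Let $V_i^b(\theta)$ be the expected utility of i when type b is run on $S_\theta$. By Lemma 6,

$$V_i^b(\theta)=\theta\,\mathbb E\exp\big(W_b(S_\theta\cup i)-W_b(S_\theta\setminus i)\big).$$

Jensen's inequality gives $\sum_i\log V_i^b(\theta)\ge n\log\theta+F_b'(\theta)$.

We have $V_i=\lambda\int_0^1V_i^A\,d\theta+\int_\lambda^1V_i^0\,d\theta$. A second application of Jensen's inequality yields

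$$\begin{aligned}
\sum_i\log V_i&\ge\lambda\big(W_A(N)-n\big)+W_0(N)-F_0(\lambda)+n(\lambda-1-\lambda\log\lambda)\\
&=W_0(N)-n+\lambda\Big[W_A(N)-\frac{F_0(\lambda)}{\lambda}-n\log\lambda\Big].
\end{aligned}\tag{8}$$

*Step 2: the average PF allocation of a sample is spread out.* Let Z be a PF allocation among the agents of $S_\lambda$, giving nothing to the others. Put $z=\mathbb EZ$. Then $z_{ij}\le\lambda$ and $\sum_iz_{ij}\le1$.

Since $v_i\cdot z_i=\lambda\,\mathbb E[v_i\cdot Z_i\mid i\in S_\lambda]$, Jensen's inequality gives

$$\sum_i\log(v_i\cdot z_i)\ge n\log\lambda+F_0(\lambda)/\lambda.\tag{9}$$

Fix a good j and order the agents so that $z_{1j}\ge z_{2j}\ge\cdots$. With the convention that an empty maximum is 0,

$$\sum_iz_{ij}^2=\mathbb E\sum_iz_{ij}Z_{ij}\le\mathbb E\max_{i\in S_\lambda}z_{ij}=\sum_i\lambda(1-\lambda)^{i-1}z_{ij}\le\sqrt{\frac{\lambda}{2-\lambda}}\,\Big(\sum_iz_{ij}^2\Big)^{1/2}.$$

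The last step is the Cauchy–Schwarz inequality. Hence $\sum_iz_{ij}^2\le\lambda/(2-\lambda)=1/4$.

*Step 3: a spread-out allocation earns a rebate.* Put c = 7/9, $a_i=1$ and $x_{ij}=cz_{ij}/(1-cz_{ij})$. This allocation is feasible, because

$$\sum_ix_{ij}=\sum_i\Big(cz_{ij}+\frac{c^2z_{ij}^2}{1-cz_{ij}}\Big)\le c+\frac{c^2}{4(1-c\lambda)}=\frac{1113}{1116}<1.$$

We have $h(x_i,1)=cz_i$, and r(1) = 1/2 in type A. Thus

$$W_A(N)\ge\sum_i\log(v_i\cdot z_i)+n\big(\tfrac12+\log c\big).$$

By (9), the bracket in (8) is at least n(1/2 + log c). Therefore

$$\frac1n\sum_i\log\frac{V_i}{u_i^*}\ge-1+\frac25\Big(\frac12+\log\frac79\Big)=\log\Big(e^{-4/5}(7/9)^{2/5}\Big).\qquad∎$$

## 6. The price of fairness: proof of Theorem 3

Run type B on N with $t=n^{-1/8}$. By Lemma 6, this is feasible and truthful. We keep the notation of that lemma and its proof, and put $s_i=1/a_i$.

### 6.1 The output is nearly a market equilibrium

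For s > 0, let H(x,s) = h(x,1/s). Its coordinates $x_js/(x_j+s)$ are jointly concave and homogeneous of degree one in (x,s). The first-order conditions therefore show that $(x_i,s_i)$ is a global maximizer of

$$\log\big(v_i\cdot H(x,s)\big)-s/t-p\cdot x\qquad(x\ge0,\ s>0).\tag{10}$$

By (7), $p\cdot x_i+s_i/t=1$. In particular, $\sum_jp_j=\sum_i p\cdot x_i\le n$. Rescaling any (x,s) so that p·x + s/t = 1 and comparing values in (10) gives

$$v_i\cdot H(x,s)\le u_i\,(p\cdot x+s/t).\tag{11}$$

For any feasible solution (x′,a′) without agent i, optimality in (10) also gives

$$\sum_{k\ne i}\big[w_k(x_k',a_k')-w_k(x_k,a_k)\big]\le\sum_{k\ne i}p\cdot(x'_k-x_k)\le p\cdot x_i.$$

So $q_i\le p\cdot x_i=r(a_i)+t$. Together with Lemma 6, this yields

$$e^{-t}h_i\le y_i\le h_i.\tag{12}$$

Applying (11) to $(x_k,s_k)$ gives $v_i\cdot y_k\le v_i\cdot h_k\le u_i\le e^t\,v_i\cdot y_i$. This is the envy bound.

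Next, define

$$d_i=\max\{v_i\cdot x:\ 0\le x_j\le t^3\text{ for all }j,\ \ p\cdot x\le1\}.$$

The bundle containing 1/n of every good satisfies these constraints, so $L_i/n\le d_i\le L_i$.

For any x satisfying the constraints, the choice s = t² gives H(x,s) ≥ x/(1+t) and p·x + s/t ≤ 1+t. By (11) and (12),

$$v_i\cdot y_i\ge e^{-t}(1+t)^{-2}d_i\ge e^{-3t}d_i.\tag{13}$$

This proves the proportionality bound.

### 6.2 Welfare

For any vector δ with $L_i/n\le\delta_i\le L_i$, define

$$U(\delta)=\Big\{u:\ 0\le u_i\le L_i,\ \ \sum_iu_i/\delta_i\le n\Big\}.$$

This set has coordinatewise maxima L. By AM–GM, its PF point is δ.

We first bound γ(L) from above. Order the agents so that $L_1\ge\dots\ge L_n$, and put l = ⌈√n⌉. Take $\delta_i=lL_i/n$ for i ≤ l, and $\delta_i=L_i/n$ otherwise. Then U(δ) contains $(L_1,\dots,L_l,0,\dots,0)$, so

$$\gamma(L)\le\frac ln+\frac{n-l}{nl}\le\frac2{\sqrt n}=2t^4.\tag{14}$$

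Now let z be an allocation with total utility OPT, and let $T=\{i:p\cdot z_i\ge t^{-3}\}$.

- If i ∉ T, the bundle $t^3z_i$ satisfies the constraints defining $d_i$. So $v_i\cdot z_i\le d_i/t^3$.
- If i ∈ T, the bundle $z_i/(p\cdot z_i)$ satisfies them. So $(v_i\cdot z_i)/d_i\le p\cdot z_i$.

Since $\sum_ip\cdot z_i\le n$, the vector equal to $v_i\cdot z_i$ on T and 0 elsewhere lies in U(d). The definition of γ(L) then gives $\gamma(L)\sum_{i\in T}v_i\cdot z_i\le\sum_id_i$. Adding the agents outside T and using (14) and (13),

$$\gamma(L)\,\mathrm{OPT}\le\Big(1+\frac{\gamma(L)}{t^3}\Big)\sum_id_i\le(1+2t)\sum_id_i\le e^{5t}\sum_iv_i\cdot y_i.$$

This is the welfare bound. When all $L_i=1$, the inequality γ(L) ≥ (2√n−1)/n of [3] shows that the mechanism obtains at least a fraction (2−o(1))/√n of OPT.

### 6.3 The constant 2 is optimal

The order of the following upper bound is due to [9]. We include a proof to obtain the constant.

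Take k = ⌈√n⌉ goods and uniformly random distinct agents $i_1,\dots,i_k$. In the profile P, agent $i_j$ has valuation $\mathbf e_j$, and every other agent values each good at 1/k. Then OPT = k.

Let $P_j$ be P with $i_j$ changed to the uniform valuation. Condition on $i_l$ for all l ≠ j. The profile $P_j$ is then fixed, and $i_j$ is uniformly distributed among its n−k+1 uniform agents. The utilities of these agents sum to at most 1. So the expected utility of $i_j$ at $P_j$ is at most 1/(n−k+1).

At $P_j$, she could instead report $\mathbf e_j$ and obtain at least $y_{i_j,j}(P)/k$. Truthfulness therefore implies $\mathbb E\,y_{i_j,j}(P)\le k/(n-k+1)$.

The uniform agents at P obtain at most 1 in total. Hence, for some realization of P, the welfare divided by OPT is at most

$$\frac{k}{n-k+1}+\frac1k=\frac{2+o(1)}{\sqrt n}.\qquad∎$$

## 7. What remains open

Theorem 1 gives the exact guarantee over all numbers of agents, but not the optimum for each fixed n. Theorem 2 separates Nash welfare from the per-agent guarantee, but I do not claim that 0.406 is optimal. The mechanisms of Theorems 1 and 3 each solve n+1 concave programs. The mechanism of Theorem 2 solves nonconcave programs and averages over subsets of agents, and I do not know an efficient implementation of it.
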